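\documentclass[a4paper,10pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\brak}[1]{\langle#1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
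\numberwithin{equation}{section}

\title[Exponents and multifractality in Kraichnan's model]
{Anomalous Exponents and the Multifractal Formalism in Kraichnan's Passive Scalar Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{passive scalar transport, Kraichnan's model, structure functions, multifractal formalism}

\begin{document}

\begin{abstract}
We study a passive scalar in $\R^d$ transported by Kraichnan's velocity field with small H\"older exponent $\alpha$. We prove that the mean structure functions of all real orders $2\le p\le c/\alpha$ obey two-sided power laws. The exponents do not depend on the initial datum, and they satisfy the formula
$\zeta_p=p(1-\alpha)-\frac{p(p-2)}{d+2}\alpha+O_p(\alpha^2)$
predicted by Bernard, Gaw\k{e}dzki and Kupiainen. For a single realization at a fixed time, we determine the scaling exponents of all orders $p\geq2$ and the optimal H\"older exponent. We also prove the Parisi--Frisch formula for the Hausdorff dimension of the sets of singular points.\\[1ex]
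\noindent\textbf{MSC (2020):} 76F55, 76F25, 60H15, 28A80.
\end{abstract}

\maketitle

\section{Introduction}

A scalar $\rho$ stirred by a turbulent flow becomes rough, and its roughness is unevenly distributed in space. At a time $T>0$ this is measured by the \emph{structure functions}
\begin{equation}\label{eq:Sp}
S_p(r)=\int_{S^{d-1}}\int_{\R^d}|\rho_T(x+re)-\rho_T(x)|^p\dd x\dd e,
\end{equation}
where $\dd e$ is the uniform probability on the sphere. One expects $S_p(r)\simeq r^{\zeta_p}$ for small $r$, with exponents that are independent of the large-scale conditions and nonlinear in $p$. Parisi and Frisch \cite{PF} proposed a geometric meaning for such exponents: the points where the field has H\"older exponent $h$ should form a set of dimension
\begin{equation}\label{eq:PF}
\inf_p\,(d+ph-\zeta_p).
\end{equation}

The main testing ground for these ideas is Kraichnan's model \cite{Kr68,Kr94}; see the review \cite{FGV}. It is the equation
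\begin{equation}\label{eq:kraichnan}
\dd\rho+\circ\dd W\cdot\nabla\rho=0\quad\text{in }\R^d,\ d\ge2,
\end{equation}
where $W$ is the centered Gaussian field with covariance
\begin{equation}\label{eq:cov}
\begin{gathered}
\EE[W(t,x)\otimes W(s,y)]=(t\wedge s)\int_{\R^d}e^{ik\cdot(x-y)}P_k^\perp\,\mu_m(k)\dd k,\\
\mu_m(k)=\frac{2\alpha d}{(d-1)|S^{d-1}|}\,(m^2+|k|^2)^{-d/2-\alpha}.
\end{gathered}
\end{equation}
Here $P_k^\perp$ is the projection onto $k^\perp$, and $\alpha\in(0,1)$ is the spatial regularity of $W$. In \eqref{eq:kraichnan} the \emph{mass} is $m=1$; other values will arise by rescaling. The prefactor of $\mu_m$ only fixes the unit of time.

The case $p=2$ is well understood. Galeati, Grotto and Maurelli \cite{GGM}, following \cite{CM}, showed that solutions gain almost $1-\alpha$ derivatives in $L^2$. Drivas, Galeati and Pappalettera \cite[Theorem 1.3]{DGP} obtained the exact time-integrated law $\EE S_2(r)\sim Cr^{2-2\alpha}$. The model owes its fame, however, to a prediction about higher orders. Gaw\k{e}dzki and Kupiainen \cite{GK} for $p=4$, and Bernard, Gaw\k{e}dzki and Kupiainen \cite{BGK} for all even $p$, found
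\begin{equation}\label{eq:GK}
\zeta_p=p(1-\alpha)-\frac{p(p-2)}{d+2}\,\alpha+O_p(\alpha^2)\qquad(\alpha\to0);
\end{equation}
their parameter is $\xi=2\alpha$. A parallel expansion in $1/d$ is due to Chertkov, Falkovich, Kolokolov and Lebedev \cite{CFKL}. Formula \eqref{eq:GK} comes from a formal expansion of homogeneous solutions (zero modes) of the degenerate equations for the $p$-point correlations. It was extended by renormalization group methods \cite{AAV} and tested numerically \cite{FMV}. The rigorous work on the correlation equations \cite{EX,Hak} gives existence of solutions and upper bounds. We know of no proof of \eqref{eq:GK}, or of \eqref{eq:PF}, for this model.

We prove both for small $\alpha$. The precise results are Theorems \ref{thm:mean} and \ref{thm:as}.

\begin{theorem}[Informal statement]\label{thm:informal}
Let $d\ge2$ and let $\alpha$ be small. There is a concave function $p\mapsto\zeta_p$ on $[2,c/\alpha]$ such that, for every nonzero $\rho_0\in L^1\cap L^2$ and every $T>0$:
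\begin{itemize}
\item[a)] $\EE S_p(r)\simeq r^{\zeta_p}$ as $r\to0$.
\item[b)] Formula \eqref{eq:GK} holds for every real $p\ge2$. Its remainder is also $O(p^{5/2}\alpha^{3/2})$, uniformly in $p\le c/\alpha$.
\end{itemize}
Moreover, almost surely on the event $\{\rho_T\ne0\}$:
\begin{itemize}
\item[c)] $S_p(r)\simeq r^{\zeta_p}$ below a critical order $p_*\sim\sqrt{d(d+2)/\alpha}$, while $S_p(r)=r^{d+ph_*+o(1)}$ for $p\ge p_*$. Here
\[
h_*=\max_p\frac{\zeta_p-d}{p}=1-2\sqrt{\frac{d\alpha}{d+2}}+O(\alpha^{3/4})
\]
is the optimal H\"older exponent of $\rho_T$.
\item[d)] For each fixed $h\in(h_*,1-C\alpha]$, the points where $\rho_T$ has H\"older exponent $h$ form a set of Hausdorff dimension \eqref{eq:PF}.
\end{itemize}
\end{theorem}

Part c) identifies the exact amount of anomalous regularization in $L^p$ for every $p\in[2,\infty]$. The distance from Lipschitz regularity, which is $\alpha$ in $L^2$, is of order $\sqrt\alpha$ in $L^\infty$.

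\begin{remark}[Scope]
i) Like the prediction \eqref{eq:GK}, the results are perturbative. They hold for each fixed $\alpha\le\alpha_0(d)$, and we prove nothing for larger $\alpha$.

ii) As in \cite{GGM,DGP} we treat the Cauchy problem. The computations of \cite{GK,BGK} were made for a forced stationary state, which we do not consider.

iii) The event $\{\rho_T\neq0\}$ has positive probability, because $\EE\rho$ solves a heat equation. It has probability one if $\int\rho_0\ne0$, because $\int\rho_t$ is conserved.
\end{remark}

The proof does not use zero modes. We observe the scalar at a scale $\ell$, in a frame that moves with the eddies larger than $\ell$. For small $\alpha$, the equation in this frame is a heat equation with a random perturbation of size $\sqrt\alpha$. This follows from a weighted and pathwise version of the negative Sobolev estimate of \cite{GGM}. Letting $\ell\to0$ as $t\to T$ turns the evolution into a product of independent random operators. The product damps everything except the local gradient, which is multiplied at each step by a random factor close to one. The exponents $\zeta_p$ are the moment Lyapunov exponents of the product, and \eqref{eq:GK} comes from It\^o's formula for the gradient. Products attached to distant points are weakly correlated, so that the scalar is a multiplicative cascade.

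Several ideas come from earlier work. Moving frames go back to Belinicher and L'vov \cite{BL}, and the approximation of small-scale transport noise by a Laplacian to Galeati \cite{Gal}. Thalabard and Mailybaev \cite{TM,MT} describe anomalous exponents through multipliers and Perron--Frobenius eigenvalues, and compute them perturbatively in shell models under a symmetry hypothesis. For diffusion in a time-independent critical drift, Morfe, Otto and Wagner \cite{MOW} related intermittency to a geometric Brownian motion on $\mathbf{SL}(d)$; our gradient follows a process of this kind to leading order. For slightly supercritical time-independent drifts, Armstrong, Bou-Rabee and Kuusi \cite{ABK} compared the operator with a Laplacian scale by scale. They proved H\"older regularity with exponent $1-C\sqrt\gamma$, where $\gamma$ is their small parameter, and argued heuristically that the square root is sharp. Our almost sure results adapt the martingale method of Kahane and Peyri\`ere \cite{KP}; the transition at $p_*$ is known for independent cascades \cite{Mol}.

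\subsection*{Outline of the paper}
Section \ref{sec:prelim} recalls the solution theory and introduces the moving frame. Section \ref{sec:sobolev} contains the PDE estimates. In Section \ref{sec:products} we construct the exponents and prove \eqref{eq:GK}. Section \ref{sec:cascade} studies the cascade in space, and Section \ref{sec:main} states and proves the main theorems.

\subsection*{Notation}
\begin{itemize}
\item We always assume $\alpha\le\alpha_0(d)\le1/8$. Constants, including those in $\lesssim$, $\simeq$ and $O(\cdot)$, depend only on $d$ unless a subscript says otherwise. In Section \ref{sec:cascade} and in the proofs of Section \ref{sec:main} they may also depend on $\alpha$, $T$, $\rho_0$ and the exponents under consideration.
\item $\brak y=(1+|y|^2)^{1/2}$, and $\gamma_t$ is the centered Gaussian density with covariance $tI$. Thus $e^{t\Delta/2}f=f*\gamma_t$.
\item $\chi(y)=\exp(-\brak y^{1/2})$. For $s\in\R$ and $a\in\{1,2\}$, $\cH^s_a$ is the Hilbert space with norm $\|u\|_{s,a}=\|\chi^au\|_{H^s}$ and scalar product $\brak{\cdot,\cdot}_{s,a}$.
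\item BDG stands for the Burkholder--Davis--Gundy upper bound in $L^p$, $p\ge1$. For continuous Hilbert-valued martingales its constant is $O(\sqrt p)$, see \cite{Dav,KS}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Structure of the noise}
For $m\in[0,1]$ we have $\mu_m\le\mu_0$, and $\mu_m\simeq\mu_0$ on $\{|k|\ge1\}$. Moreover, for $R>0$ and $j=1,2$,
\begin{equation}\label{eq:mu}
\int_{|k|>R}P_k^\perp\mu_0\dd k=R^{-2\alpha}I,\qquad
\int_{|k|\le R}|k|^j\mu_0\dd k\lesssim\alpha R^{j-2\alpha},\qquad
\mu_0-\mu_m\lesssim\frac m{|k|}\,\mu_0 .
\end{equation}
Thus the modes $|k|>1$ have total variance of order one, while each of their dyadic shells contributes only $O(\alpha)$. This is the source of smallness in the whole paper.

Let $m>0$ and let $B$ be a cylindrical Wiener process on $L^2(\R^d;\R^d)$ with respect to a filtration $(\cF_t)$. We realize the noise as $W=K*B$, where
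\[
K(x)=(2\pi)^{-d/2}\int_{\R^d}e^{ik\cdot x}\sqrt{\mu_m(k)}\,P_k^\perp\dd k .
\]
Restricting the integral to $|k|\le1$ defines $K^<$ and the smooth field $W^<=K^<*B$. The latter generates a stochastic flow of volume-preserving diffeomorphisms \cite{Kun}. If $W$ has mass $1$, then
\begin{equation}\label{eq:scaling}
\ell^{-1}W(\ell^{2-2\alpha}t,\ell y)\quad\text{has mass }\ell .
\end{equation}

\subsection{Notion of solution}
We interpret \eqref{eq:kraichnan} in the It\^o form, which is the case $\nu=0$ of
\begin{equation}\label{eq:ito}
\dd\rho^\nu+\nabla\rho^\nu\cdot\dd W=\Big(\frac{c_m}2+\nu\Big)\Delta\rho^\nu\dd t,\qquad c_mI=\int P_k^\perp\mu_m\dd k .
\end{equation}
We use the following facts from \cite[Theorem 2.7, Lemma 2.8 and Proposition 2.9]{GGM}. By \eqref{eq:scaling} they hold for every $m>0$.

\begin{theorem}\label{thm:known}
Let $\rho_0\in L^1\cap L^2$ and $\nu\ge0$. Equation \eqref{eq:ito} has a probabilistically strong solution, unique among adapted solutions which are weakly continuous in $L^2$ and bounded in $L^1$. Almost surely, for all $t$,
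\[
\|\rho^\nu_t\|_{L^1}\le\|\rho_0\|_{L^1},\qquad
\|\rho^\nu_t\|_{L^2}^2+2\nu\int_0^t\|\nabla\rho^\nu_r\|_{L^2}^2\dd r\le\|\rho_0\|_{L^2}^2,
\]
the integral being omitted if $\nu=0$. As $\nu\to0$, $\rho^\nu$ converges to the inviscid solution $\rho$ in $L^2(\Omega;C([0,T];H^{-1/2}))$, for every $T$.
\end{theorem}

\subsection{The moving frame}\label{ss:frame}
Let $m\in(0,1]$ and let $X$ solve $\dd X=W^<(\dd t,X)$. By L\'evy's theorem, the shifted noise $B^X(\dd t,y)=B(\dd t,X_t+y)$ is again a cylindrical Wiener process. Let $B^j$ be its coordinates in an orthonormal basis $(f_j)$. The It\^o--Wentzell formula, applied to mollifications of $\rho$, shows that $u_t(y)=\rho_t(X_t+y)$ solves the \emph{local equation}
\begin{equation}\label{eq:local}
\dd u+\sum_j\sigma_j\cdot\nabla u\dd B^j=\Div(A\nabla u)\dd t,\qquad \sigma_j=K*f_j-(K^<*f_j)(0).
\end{equation}
Here
\[
A(y)=\frac12\sum_j\sigma_j\otimes\sigma_j(y)=\frac{\kappa_m}2I+\int_{|k|\le1}(1-\cos k\cdot y)P_k^\perp\mu_m\dd k,
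\qquad \kappa_mI=\int_{|k|>1}P_k^\perp\mu_m\dd k .
\]
The fields $\sigma_j$ and the matrix $A$ are divergence free. By \eqref{eq:mu},
\begin{equation}\label{eq:A}
|\nabla^n(A-\tfrac12I)(y)|\lesssim_n\alpha\brak y\qquad(n\ge0).
\end{equation}
The change of frame can be inverted, since $\dd X=(K^<*\dd B^X)(0)$. So Theorem \ref{thm:known} provides strong solutions of \eqref{eq:local}, with or without an additional term $\nu\Delta u\dd t$, for data in $L^1\cap L^2$.

A sum over $j$ of an expression quadratic in $\sigma_j$ depends only on the covariance of the noise. It can therefore be computed \emph{mode by mode}: evaluate the expression on the fields
\begin{equation}\label{eq:modes}
\sigma(y)=e\,(\cos k\cdot y-\one_{|k|\le1}),\qquad\sigma(y)=e\sin k\cdot y,
\end{equation}
sum over both fields and over $e$ in an orthonormal basis of $k^\perp$, and integrate against $\mu_m(k)\dd k$. For instance, $2\Div(A\nabla u)$ is obtained in this way from $(\sigma\cdot\nabla)^2u$.

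\section{Evolution of weighted negative Sobolev norms}\label{sec:sobolev}

All estimates of this section are uniform in $m\in(0,1]$ and $\alpha\le\alpha_0$.

\begin{lemma}\label{lem:coercive}
Let $s\in\{\frac14,\frac12,1\}$, $a\in\{1,2\}$ and $u\in C_c^\infty$. Then
\begin{align}
2\brak{u,\Div(A\nabla u)}_{-s,a}+\sum_j\|\sigma_j\cdot\nabla u\|_{-s,a}^2&\le-C^{-1}\|u\|_{1-\alpha-s,a}^2+C\|u\|_{-s,a}^2,\label{eq:drift}\\
\sum_j\|\sigma_j\cdot\nabla u\|_{-s,2}^2&\lesssim\alpha\|u\|_{9/8-s,1}^2,\label{eq:HS}\\
\sum_j\brak{u,\sigma_j\cdot\nabla u}_{-s,a}^2&\lesssim\alpha\|u\|_{-s,a}^2\|u\|_{1-\alpha-s,a}^2\qquad\text{if }s\le\tfrac12.\label{eq:QV}
\end{align}
\end{lemma}

Since $\mu_m$ is integrable, \eqref{eq:drift} and \eqref{eq:QV} extend by density to $\cH^{1-s}_a$, and \eqref{eq:HS} to $\cH_1^{9/8-s}$.

\begin{proof}
Put $v=\chi^au$, $b=-a\nabla\log\chi$ and $J=(1-\Delta)^{-s}$. Then $\chi^a\nabla u=(\nabla+b)v$ and $|\nabla^nb|\lesssim_n\brak y^{-1/2-n}$. We compute mode by mode.

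\emph{Step 1: the modes $|k|\le1$.} Let $\sigma$ be as in \eqref{eq:modes}, and set $\phi=\sigma\cdot b$ and $L=\sigma\cdot\nabla+\phi$. We have $|\sigma|\lesssim\min(1,|k||y|)$. Hence, in every $C^n_b$ norm,
\[
\sigma=O(1),\qquad\phi=O(|k|^{1/2}),\qquad\nabla\sigma,\ \nabla\phi,\ \chi\sigma=O(|k|).
\]
It follows that $\Theta=JL+L^*J=[J,\sigma]\cdot\nabla+J\phi+\phi J$ is a pseudodifferential operator of order $-2s$ with symbol seminorms $O(|k|^{1/2})$. The commutator $[\Theta,\nabla]$ has the same order and seminorms $O(|k|)$. So does
\[
\Theta L+L^*\Theta=\sigma\cdot[\Theta,\nabla]+[\Theta,\sigma]\cdot\nabla+\Theta\phi+\phi\Theta .
\]
The mode contributes $\frac12\brak{v,(\Theta L+L^*\Theta)v}_{L^2}=O(|k|)\|v\|_{H^{-s}}^2$ to \eqref{eq:drift}. It contributes $O(|k|^2)\|u\|_{1-s,1}^2$ to \eqref{eq:HS}, and $\frac14\brak{v,\Theta v}_{L^2}^2=O(|k|)\|v\|_{H^{-s}}^4$ to \eqref{eq:QV}. Integration against $\mu_m$ produces a factor $\alpha$, by \eqref{eq:mu}.

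\emph{Step 2: the modes $|k|>1$ in \eqref{eq:drift} and \eqref{eq:HS}.} For a vector field $f$, these modes contribute $\int\overline{\hat f}\cdot\mathsf R\hat f\dd\xi$ to $\sum_j\|\sigma_j\cdot f\|^2_{H^{-s}}$, where
\[
\mathsf R(\xi)=\int_{|k|>1}\brak{\xi+k}^{-2s}P_k^\perp\mu_m\dd k .
\]
The region $|k|\le|\xi|/2$ contributes $O(\brak\xi^{-2s}(1-\brak\xi^{-2\alpha}))$ to $\mathsf R$. As $2s\le d$, the rest contributes $O(\alpha\brak\xi^{-2s-2\alpha}\log(2+|\xi|))$. Therefore
\[
|\mathsf R(\xi)|\lesssim\brak\xi^{-2s}\min\{1,\alpha\log(2+|\xi|)\}.
\]
This proves \eqref{eq:HS}. It also shows that the contribution to \eqref{eq:drift} is $\int F|\hat v|^2\dd\xi+O(\|v\|_{H^{1/2-s}}^2)$, where the error collects the terms containing $b$, and
\[
F(\xi)=\int_{|k|>1}|P_k^\perp\xi|^2\big(\brak{\xi+k}^{-2s}-\brak\xi^{-2s}\big)\mu_m\dd k
\]
is the analogue of the flux function of \cite{GGM}.

The function $F$ is bounded on $|\xi|\le2$. Let $|\xi|>2$. On $|k|\le|\xi|/2$, the symmetry $k\mapsto-k$, Taylor's formula and \eqref{eq:mu} bound the integral by $C\alpha|\xi|^{2-2\alpha-2s}$. Since $|P_k^\perp\xi|\le\min(|\xi|,|\xi+k|)$, the quantity $|P_k^\perp\xi|^2\brak{\xi+k}^{-2s}$ is $O(|\xi|^2|k|^{-2s})$ on $|k|>|\xi|/2$. Its integral there is again $O(\alpha|\xi|^{2-2\alpha-2s})$. The negative term on $|k|>|\xi|/2$ has size $\simeq|\xi|^{2-2\alpha-2s}$, with no factor $\alpha$. For small $\alpha_0$ we obtain
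\[
F(\xi)\le-C^{-1}\brak\xi^{2-2\alpha-2s}+C\brak\xi^{-2s}.
\]
The $H^{1/2-s}$ norm is absorbed by interpolation, and \eqref{eq:drift} follows.

\emph{Step 3: the modes $|k|>1$ in \eqref{eq:QV}.} The part containing $b$ is at most
\[
C\alpha\|b\,v\,Jv\|_{H^{-d/2}}^2\lesssim\alpha\|v\|_{L^2}^2\|Jv\|_{H^s}^2,
\]
by the H\"older and Sobolev inequalities. This suffices because $1-\alpha-s>0$. It remains to bound $\int_{|k|>1}|I(k)|^2\mu_m\dd k$, where $I(k)=\int Jv\,e^{ik\cdot y}e\cdot\nabla v\dd y$ and $e\perp k$. Plancherel's identity and the symmetry $\xi\mapsto-\xi-k$ give
\begin{align*}
|I(k)|&=\Big|\int_{|\xi|\le|\xi+k|}e\cdot\xi\,\big(\brak{\xi+k}^{-2s}-\brak\xi^{-2s}\big)\hat v(\xi)\overline{\hat v(\xi+k)}\dd\xi\Big|\\
&\lesssim\int\brak\xi^{-2s}\min(|k|,\brak\xi)\,|\hat v(\xi)||\hat v(\xi+k)|\dd\xi .
\end{align*}
By the Cauchy--Schwarz inequality,
\[
|I(k)|^2\lesssim\|v\|_{H^{-s}}^2|k|^2\int_{2\brak\xi\ge|k|}\brak\xi^{-2s}|\hat v(\xi)|^2\dd\xi
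+\|v\|_{H^{1-\alpha-s}}^2\int_{2\brak\xi<|k|}\brak\xi^{2\alpha-2s}|\hat v(\xi+k)|^2\dd\xi .
\]
For the first term, integrate in $k$ using \eqref{eq:mu}. In the second, $\xi'=\xi+k$ satisfies $|\xi|\le|\xi'|\simeq|k|$. Thus $\mu_m(k)\lesssim\alpha\brak{\xi'}^{-d-2\alpha}$, while $\int_{|\xi|\le|\xi'|}\brak\xi^{2\alpha-2s}\dd\xi\lesssim\brak{\xi'}^{d+2\alpha-2s}$. Both terms give $C\alpha\|v\|^2_{H^{-s}}\|v\|_{H^{1-\alpha-s}}^2$.
\end{proof}

The factor $\alpha$ in \eqref{eq:QV} yields moments up to order $1/\alpha$.

\begin{proposition}\label{prop:local}
For $u_0\in\cH_1^{-1/2}$, equation \eqref{eq:local} has a unique adapted solution $u_t=U_tu_0$ in $L^2(\Omega\times[0,2];\cH_1^0)$. It is a measurable function of the driving noise. There is $c_0(d)>0$ such that the following holds if $2\le p\le c_0/\alpha$ and $\|u_0\|_{-1/2,1}\le1$. First,
\begin{equation}\label{eq:energy}
\Big\|\sup_{t\le2}\big(\|u_t\|_{-1/2,1}^2+t\|u_t\|_{-1/4,1}^2\big)+\int_0^2\big(\|u_t\|_{3/8,1}^2+t\|u_t\|_{5/8,1}^2\big)\dd t\Big\|_{L^{p/2}(\Omega)}\lesssim1 .
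\end{equation}
Second, both for $s=1$, $t\in[0,2]$ and for $s=\frac12$, $t\in[\frac12,2]$,
\begin{equation}\label{eq:heat}
\|u_t-e^{t\Delta/2}u_0\|_{L^p(\Omega;\cH_2^{-s})}\lesssim\sqrt{p\alpha},\qquad\|\EE u_t-e^{t\Delta/2}u_0\|_{-s,2}\lesssim\alpha .
\end{equation}
\end{proposition}

\begin{proof}
Uniqueness follows from It\^o's formula in the triple $\cH_2^0\subset\cH_2^{-1}\subset\cH_2^{-2}$ and \eqref{eq:drift} with $s=1$.

Let $u_0\in C_c^\infty$, and let $u$ first be the viscous solution of Section \ref{ss:frame}, with $0<\nu\le1$. It is bounded in $L^\infty_tL^2\cap L_t^2H^1$ by a deterministic constant, and $\nu\brak{u,\Delta u}_{-s,1}\le C\|u\|^2_{-s,1}$. Set
\[
\cE=\|u\|_{-1/2,1}^2+t\|u\|_{-1/4,1}^2,\qquad\cD=\|u\|_{1/2-\alpha,1}^2+t\|u\|_{3/4-\alpha,1}^2 .
\]
We apply It\^o's formula, \eqref{eq:drift} and \eqref{eq:QV}, and absorb by interpolation the term $\|u\|_{-1/4,1}^2$ produced by the factor $t$. This gives
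\[
\dd\cE+C^{-1}\cD\dd t\le C\cE\dd t+\dd M,\qquad\dd[M]\lesssim\alpha\,\cE\cD\dd t,
\]
with $M$ a martingale. The variable $Y=\sup_{t\le2}\cE+\int_0^2\cD\dd t$ is bounded, and $[M]_2\lesssim\alpha Y^2$. Multiplying by $e^{-Ct}$ and using BDG, we get $\|Y\|_{L^{p/2}}\le C+C\sqrt{p\alpha}\,\|Y\|_{L^{p/2}}$. For small $c_0$ this gives \eqref{eq:energy}, uniformly in $\nu$. The bound passes to $\nu=0$ by Theorem \ref{thm:known} and Fatou's lemma. Density and linearity then give existence, and \eqref{eq:energy}, for all $u_0$.

For \eqref{eq:heat}, write
\[
u_t-e^{(t-t')\Delta/2}u_{t'}=\int_{t'}^te^{(t-r)\Delta/2}\Big(\Div\big((A-\tfrac12I)\nabla u_r\big)\dd r-\sum_j\sigma_j\cdot\nabla u_r\dd B^j_r\Big).
\]
The heat equation is well posed in the triple $\cH_2^{1-s}\subset\cH_2^{-s}\subset\cH_2^{-1-s}$. Put $Y_s^2=\int_{t'}^t\|u_r\|_{9/8-s,1}^2\dd r$. By \eqref{eq:A}, the $\dd r$ integral is $O(\alpha Y_s)$ in $\cH_2^{-s}$. The stochastic integral is centered, and by \eqref{eq:HS} and BDG it is $O(\sqrt{p\alpha}\,\|Y_s\|_{L^p})$ in $L^p(\Omega;\cH_2^{-s})$. For $s=1$, take $t'=0$ and use \eqref{eq:energy}. For $s=\frac12$, take $t'=\frac14$. The remaining term $e^{(t-1/4)\Delta/2}(u_{1/4}-e^{\Delta/8}u_0)$ is controlled by the case $s=1$ and the smoothing of the heat flow.
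\end{proof}

\begin{lemma}\label{lem:stability}
Consider two local equations, possibly with different masses, written with the same Brownian motions. Let their coefficients $(\sigma_j)$, $(\sigma'_j)$ be any deterministic families with the covariances prescribed by \eqref{eq:local}. Suppose that
\begin{equation}\label{eq:close}
\sum_j|\sigma_j(y)-\sigma'_j(y)|^2\le\delta^2\brak y^2 .
\end{equation}
For $2\le p\le c_0/(2\alpha)$ there is $\theta=\theta(p)>0$ such that, for $t\in[\frac12,2]$,
\[
\|U_tu_0-U'_tu_0\|_{L^p(\Omega;\cH_2^{-1/2})}\lesssim\delta^\theta\|u_0\|_{-1/2,1}.
\]
\end{lemma}

\begin{proof}
We may assume $\delta\le1$ and $\|u_0\|_{-1/2,1}=1$. The difference $w=u-u'$ solves the first equation with the additional terms
\[
-\sum_j\Div\big((\sigma_j-\sigma_j')u'\big)\dd B^j+\Div\Div\big((A-A')u'\big)\dd t .
\]
We have $\sum_j|\sigma_j|^2\lesssim\brak y$ and $|A-A'|\lesssim\delta\brak y^2$, and $\chi\brak y^2$ is bounded. So It\^o's formula, \eqref{eq:drift} and the Cauchy--Schwarz inequality give
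\[
\frac{\dd}{\dd t}\EE\|w\|_{-1,2}^2\le C\,\EE\|w\|_{-1,2}^2+C\delta\,\EE\big(\|u\|_{0,1}^2+\|u'\|_{0,1}^2\big).
\]
By \eqref{eq:energy}, $\EE\|w_t\|_{-1,2}^2\lesssim\delta$. Now interpolate with the bound on $w_t$ in $L^{2p}(\Omega;\cH_2^{-1/4})$ given by \eqref{eq:energy}.
\end{proof}

\section{Asymptotic behavior of products of solution operators}\label{sec:products}

\subsection{One step}
Constants solve \eqref{eq:local}, so we work in the quotient $\cV=\cH_1^{-1/2}/\R$. We identify $g\in\R^d$ with the function $y\mapsto g\cdot y$. Then
\[
\Pi u=(\nabla u*\gamma_1)(0)
\]
is a projection of $\cV$ onto $\R^d$. Put $\Pi^\perp=I-\Pi$. We equip $\cV$ with the norm
\[
\|u\|=|\Pi u|+\inf_{z\in\R}\|\Pi^\perp u-z\|_{-1/2,1},
\]
which is equivalent to the quotient norm. For random elements of $\R$, $\R^d$ or $\cV$, we write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm.

For $\lambda\ge5$ define
\[
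Zu(y)=\lambda u(y/\lambda),\qquad\tau=1-\lambda^{-2},\qquad\tilde\tau=\frac{\tau}{1-\lambda^{2\alpha-2}}\in[1,2],
\]
and
\[
\cT=ZU_\tau,\qquad\widetilde\cT=ZU_{\tilde\tau},\qquad\overline\cT=Ze^{\tau\Delta/2}.
\]
The operator $\cT$ passes from one scale to the next, and $\widetilde\cT$ will be used for the last step, which ends at time $T$. The zoom $Z$ maps $\cH_2^{-1/2}$ boundedly into $\cH_1^{-1/2}$, because $\chi(\lambda\,\cdot)/\chi^2$ is a Schwartz function.

\begin{lemma}\label{lem:gap}
The operator $\overline\cT$ fixes linear functions, and $\Pi\overline\cT=\Pi$. One can choose $\lambda=\lambda(d)$ so that
\[
\|\overline\cT v\|\le\tfrac18\|v\|,\qquad|\Pi Ze^{\tilde\tau\Delta/2}v|\le\tfrac18\|v\|\qquad\forall\,v\in\ker\Pi .
\]
\end{lemma}

\begin{proof}
We have $\Pi Ze^{t\Delta/2}u=(\nabla u*\gamma_{t+\lambda^{-2}})(0)$. This gives $\Pi\overline\cT=\Pi$. It also gives the second inequality, since $\tilde\tau+\lambda^{-2}=1+O(\lambda^{-1})$. Next, $|\nabla^2e^{\tau\Delta/2}v|\lesssim\|v\|/\chi$. By Taylor's formula, $\overline\cT v$ differs from an affine function by at most $C\lambda^{-1}|y|^2\chi(y/5)^{-1}\|v\|$. Since $\overline\cT v=\Pi^\perp\overline\cT v$, we get $\|\overline\cT v\|\lesssim\lambda^{-1}\|v\|$.
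\end{proof}

We fix this $\lambda$. By \eqref{eq:heat} there is $C_1(d)$ such that, with $\eps=C_1\sqrt{p\alpha}$,
\begin{equation}\label{eq:onestep}
\|\cT u-\overline\cT u\|_p\le\eps\|u\|,\qquad\|\widetilde\cT u-Ze^{\tilde\tau\Delta/2}u\|_p\le\eps\|u\|,\qquad\|\EE\cT u-\overline\cT u\|\lesssim\alpha\|u\| .
\end{equation}
From now on $2\le p\le\bar p:=c/\alpha$. The constant $c(d)\le c_0/4$ is small enough that $\eps\le1/20$. It may be decreased further below, and $\alpha_0$ is chosen after it.

Write $\cT^m$ to indicate the mass, and drive all these operators by the same cylindrical process. For $m'\le m$, the left-hand side of \eqref{eq:close} is at most
\[
C\brak y^2\int\min(1,|k|^2)(\mu_0-\mu_m)\dd k\lesssim m\brak y^2 .
\]
By Lemma \ref{lem:stability}, $\cT^m$ converges as $m\to0$ to a linear map $\cT^0:\cV\to L^p(\Omega;\cV)$, and for some $\theta=\theta(p)>0$,
\begin{equation}\label{eq:massless}
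\|\cT^mu-\cT^0u\|_p\lesssim m^\theta\|u\| .
\end{equation}
The limit satisfies the first bound in \eqref{eq:onestep}. All these operators commute in law with the action of $O(d)$. They can be applied to a random $u$ independent of the noise, and the estimates then hold conditionally on $u$.

\subsection{Existence of the exponents}
For a random $u\in L^p(\Omega;\cV)$ put $G(u)=\|\Pi u\|_p$ and $H(u)=\|\Pi^\perp u\|_p$. We call $u$ \emph{flat} if $H(u)\le G(u)/2$. We call a seminorm $N$ on $\cV$ \emph{admissible} if it is $O(d)$-invariant, $N(e_1)>0$, and $N(v)\le N(e_1)\|v\|$ for $v\in\ker\Pi$. Examples are $|\Pi\cdot|$ and $\|\cdot\|$. By invariance, $N(g)=N(e_1)|g|$ for $g\in\R^d$. Hence
\begin{equation}\label{eq:adm}
|\Pi u|-\|\Pi^\perp u\|\le\frac{N(u)}{N(e_1)}\le\|u\|,\qquad\text{and}\qquad\tfrac12G(u)\le\frac{\|N(u)\|_p}{N(e_1)}\le\tfrac32G(u)\ \text{ if $u$ is flat}.
\end{equation}

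\begin{lemma}\label{lem:cone}
Let $\cT=\cT^m$ with $m\in[0,1]$, and let $u$ be independent of $\cT$. Write $G,H$ for $G(u),H(u)$ and $G',H'$ for $G(\cT u),H(\cT u)$.
\begin{itemize}
\item[i)] If $u$ is flat, then $\cT u$ is flat and $|G'-G|\le\frac32\eps G$. If $H\le3\eps G$, then $H'\le3\eps G'$.
\item[ii)] If $G\le2H$, then $H'\le H/2$.
\item[iii)] If $N$ is admissible, so is $v\mapsto\|N(\cT v)\|_p$. For $m>0$ the seminorm $v\mapsto\|\Pi\widetilde\cT v\|_p$ is admissible, and its value at $e_1$ lies in $[1-\eps,1+\eps]$.
\end{itemize}
\end{lemma}

\begin{proof}
Lemma \ref{lem:gap} and \eqref{eq:onestep} give $|G'-G|\le\eps(G+H)$ and $H'\le H/8+\eps(G+H)$. Since $\eps\le1/20$, i) and ii) follow. In iii), the new seminorm is at least $(1-\eps)N(e_1)$ at $e_1$, and at most $(\frac18+\eps)N(e_1)\|v\|$ at $v\in\ker\Pi$. The argument for $\widetilde\cT$ is the same.
\end{proof}

Given $m\in[0,1]$, let $\cT_0,\cT_1,\dots$ be independent, with $\cT_n$ of mass $m\lambda^{-n}$.

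\begin{proposition}\label{prop:exponent}
There is $\Lambda_p$, with $|\Lambda_p-1|\le\frac32\eps$, such that for all $m\in[0,1]$, all $i\le n$ and every admissible $N$, the seminorm
\[
N_{i,n}(u)=\|N(\cT_{n-1}\cdots\cT_iu)\|_p
\]
is admissible and $N_{i,n}(e_1)\simeq_p\Lambda_p^{n-i}N(e_1)$. For $m=0$ the implicit constants can be taken to be $\frac13$ and $3$.
\end{proposition}

\begin{proof}
Admissibility follows from Lemma \ref{lem:cone}. We may assume $i=0$ and $N(e_1)=1$. Put $u_n=\cT_{n-1}\cdots\cT_0e_1$ and $G_n=G(u_n)$. Every $u_n$ is flat.

Let $m=0$. We apply \eqref{eq:adm} to $u_n$ and the seminorm $u\mapsto\|\Pi\cT_{n+j-1}\cdots\cT_nu\|_p$, and obtain
\[
\tfrac12G_nG_j\le G_{n+j}\le\tfrac32G_nG_j .
\]
By Fekete's lemma, $\Lambda_p=\lim G_n^{1/n}$ exists and $\frac23\Lambda_p^n\le G_n\le2\Lambda_p^n$. Another use of \eqref{eq:adm} proves the claim.

Let $m>0$. Denote by $N^0_j$ the seminorm $N_{0,j}$ of the massless case, and put $b_j=\|N^0_{n-j}(u_j)\|_p$. Then $b_0\simeq\Lambda_p^n$ and $b_n=N_{0,n}(e_1)$. By \eqref{eq:adm}, $b_j\simeq\Lambda_p^{n-j}G_j$, so that $b_{j+1}\simeq b_j$. The numbers $b_j$ and $b_{j+1}$ are the values of $\|N^0_{n-j-1}(\cT u_j)\|_p$ for $\cT$ of mass $0$ and of mass $m\lambda^{-j}$. So \eqref{eq:massless} gives $|b_{j+1}-b_j|\lesssim\lambda^{-j\theta}b_j$. Therefore $b_n\simeq_pb_0$.
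\end{proof}

We define the exponents by
\begin{equation}\label{eq:zeta}
\Lambda_p^p=\lambda^{p-\zeta_p}.
\end{equation}
The next result is the counterpart of a theorem of Heurteaux \cite{Heu} on quasi-Bernoulli measures.

\begin{proposition}\label{prop:C1}
The function $p\mapsto\zeta_p$ is concave on $[2,\bar p]$ and of class $C^1$ on $(2,\bar p)$.
\end{proposition}

\begin{proof}
Take $m=0$ and $u_n$ as above. The function $\Psi(p)=p\log\Lambda_p=\lim\frac1n\log\EE|\Pi u_n|^p$ is convex, so we only have to exclude corners. For a finite sequence $\mathbf p=(p_0,p_1,\dots)$ in $[2,\bar p]$ put, with $0/0=0$,
\[
w(\mathbf p)=\prod_l\Big(\frac{\|u_{l+1}\|}{\|u_l\|}\Big)^{p_l}e^{-\Psi(p_l)} .
\]
By Proposition \ref{prop:exponent} and \eqref{eq:adm}, the conditional $L^p$ norm of $u_{n+j}$ given $u_n$ lies between $\frac13\Lambda_p^j(|\Pi u_n|-\|\Pi^\perp u_n\|)$ and $3\Lambda_p^j\|u_n\|$. Since $u_n$ is flat for every $p$, the event $\{\|\Pi^\perp u_n\|\le\frac34|\Pi u_n|\}$ carries at least half of $\EE|\Pi u_n|^p$. Hence there is $C=C(\bar p)$ such that $\EE w(\mathbf p)\le C$ if $\mathbf p$ consists of at most three constant blocks, and $\EE w(\mathbf p)\ge1/C$ if it consists of at most two.

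Suppose that $\Psi'$ jumps by $\kappa>0$ at $p$. Fix integers $J,L$, let $n$ be large and put $\delta=L/n$. We use sequences of length $Jn$. Let $f=w(p,\dots,p)^{1/2}$. For $1\le a\le J$ let $f_a=w(\mathbf p^a)^{1/2}$, where $\mathbf p^a$ equals $p+\delta$ in the first $an$ places and $p-\delta$ afterwards. We have
\[
\tfrac12\Psi(p+\delta)+\tfrac12\Psi(p-\delta)-\Psi(p)\ge\tfrac12\kappa\delta,\qquad
\tfrac12\Psi(p\pm\delta)+\tfrac12\Psi(p)-\Psi(p\pm\tfrac\delta2)=o(\delta).
\]
It follows that $\EE f_af_b\le Ce^{-|a-b|\kappa L/2}$ and $\liminf_n\EE ff_a\ge1/C$. The Cauchy--Schwarz inequality for $\EE[f\sum_af_a]$ gives
\[
J^2\le C^4\big(J+J^2e^{-\kappa L/2}\big),
\]
which is false for large $J$ and $L$.
\end{proof}

\subsection{Expansion of the exponents}

\begin{proposition}\label{prop:expansion}
For $2\le p\le\bar p$,
\begin{equation}\label{eq:expansion}
\Big|\zeta_p-p+\frac{p(p+d)}{d+2}\,\alpha\Big|\le\min\big\{Cp^{5/2}\alpha^{3/2},\,C_p\,\alpha^2\big\}.
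\end{equation}
\end{proposition}

Since $\frac{p(p+d)}{d+2}=p+\frac{p(p-2)}{d+2}$, this contains \eqref{eq:GK}.

\begin{proof}
\emph{Step 1: the gradient during one step.} Take $m=1$, $u_n=\cT_{n-1}\cdots\cT_0e_1$ and $G_n=G(u_n)$. Then $G_n\simeq_p\Lambda_p^n$ and $H(u_n)\le3\eps G_n$. Fix $n$, and let $v_t=U_tu_n$, $t\in[0,\tau]$, be the solution that defines $u_{n+1}$. Put
\[
g_t=(\nabla v_t*\gamma_{1-t})(0),\qquad w_t=v_t-g_t,\qquad r_t=v_t-e^{t\Delta/2}u_n .
\]
Then $g_0=\Pi u_n$, $g_\tau=\Pi u_{n+1}$, and
\begin{equation}\label{eq:w}
g_t-g_0=(\nabla r_t*\gamma_{1-t})(0),\qquad w_t=e^{t\Delta/2}\Pi^\perp u_n+r_t-(g_t-g_0).
\end{equation}
In this proof $w_t$ is measured in the norm $|\cdot|_\circ$ of $\cH_2^{-1}/\R$. By \eqref{eq:heat}, $\|g_t-g_0\|_p+\||w_t|_\circ\|_p\lesssim\eps G_n$. For small $c$ we obtain
\begin{equation}\label{eq:wsmall}
\|g_t\|_p\simeq G_n,\qquad\||w_t|_\circ\|_p\lesssim\eps\|g_t\|_p .
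\end{equation}

Testing \eqref{eq:local} gives $\dd g_t=\eta_0(v_t)\dd t+\sum_{j\ge1}\eta_j(v_t)\dd B^j$, where
\[
\eta_0(v)=\big(\nabla\gamma_{1-t}*\Div((A-\tfrac12I)\nabla v)\big)(0),\qquad\eta_j(v)=-\big(\nabla\gamma_{1-t}*(\sigma_j\cdot\nabla v)\big)(0).
\]
The functional $\eta_0$ vanishes on affine functions, since $\Div A=0$. Moreover
\begin{equation}\label{eq:eta}
|\eta_0(v)|\lesssim\alpha|v|_\circ,\qquad\sum_{j\ge1}|\eta_j(v)|^2\lesssim\alpha|v|_\circ^2 .
\end{equation}
The first bound follows from \eqref{eq:A}. In the second, a low mode contributes $O(|k|^2|v|_\circ^2)$. The high modes contribute at most $C\alpha\|v\nabla^2\gamma_{1-t}\|_{H^{-1}}^2$, because $\mu_m\lesssim\alpha\brak k^{-2}$ on $|k|>1$.

\emph{Step 2: the leading term.} On a linear function $g$, a mode by mode computation gives
\[
\sum_{j\ge1}\eta_j(g)\otimes\eta_j(g)=\int k\otimes k\,|P_k^\perp g|^2e^{-(1-t)|k|^2}\mu_{\lambda^{-n}}\dd k
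=\frac{(d+1)|g|^2I-2g\otimes g}{(d-1)(d+2)}\,a_n(t),
\]
where
\[
a_n(t)=\frac{d-1}d\int|k|^2e^{-(1-t)|k|^2}\mu_{\lambda^{-n}}\dd k\ \nearrow\ \alpha\,\Gamma(1-\alpha)(1-t)^{\alpha-1}\qquad(n\to\infty).
\]
This matrix has trace $|g|^2a_n$, and its eigenvalue in the direction $g$ is $|g|^2a_n/(d+2)$. Its contraction with
\[
\tfrac12\nabla^2|g|^p=\tfrac p2|g|^{p-2}\big(I+(p-2)|g|^{-2}g\otimes g\big)
\]
is therefore $\frac{p(p+d)}{2(d+2)}|g|^pa_n$. It\^o's formula, with $v_t=g_t+w_t$, now yields
\begin{equation}\label{eq:momentODE}
\frac{\dd}{\dd t}\EE|g_t|^p=\frac{p(p+d)}{2(d+2)}\,a_n(t)\,\EE|g_t|^p+\alpha\,\EE\phi_t(g_t,w_t)+O\big(p^2\alpha\,\EE[|g_t|^{p-2}|w_t|_\circ^2]\big).
\end{equation}
Here $\alpha\phi_t(g,w)$ collects the terms that are linear in $w$. By \eqref{eq:eta}, $|\phi_t(g,w)|\lesssim p^2|g|^{p-1}|w|_\circ$. By H\"older's inequality and \eqref{eq:wsmall}, the last two terms of \eqref{eq:momentODE} are $O(p^2\alpha\eps)\EE|g_t|^p$ and $O(p^2\alpha\eps^2)\EE|g_t|^p$ respectively. Also
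\[
\lim_{n\to\infty}\int_0^\tau a_n\dd t=\Gamma(1-\alpha)(1-\lambda^{-2\alpha})=2\alpha\log\lambda+O(\alpha^2).
\]
Hence, as $n\to\infty$,
\[
\log\frac{G_{n+1}^p}{G_n^p}=\frac{p(p+d)}{d+2}\,\alpha\log\lambda+O(p^2\alpha\eps)+o(1).
\]
Averaging over $n$ and using \eqref{eq:zeta} proves the first bound in \eqref{eq:expansion}.

\emph{Step 3: fixed $p$.} It suffices to show $|\EE\phi_t(g_t,w_t)|\lesssim_p\alpha G_n^p$. In view of the first bound we may assume that $\alpha$ is small in terms of $p$, so that $G_i^p\le2^{n-i}G_n^p$ for $i\le n$. We have
\[
\Pi^\perp u_n=\sum_{i<n}\overline\cT^{\,n-1-i}\,\Pi^\perp(\cT_i-\overline\cT)u_i .
\]
Inserting this into \eqref{eq:w} gives $w_t=\sum_{i\le n}w^{(i)}$, where $w^{(n)}=r_t-(g_t-g_0)$. By Lemma \ref{lem:gap}, \eqref{eq:heat} and \eqref{eq:onestep},
\[
\||w^{(i)}|_\circ\|_p\lesssim8^{i-n}\eps G_i,\qquad\||\EE[w^{(i)}\mid u_i]|_\circ\|_p\lesssim8^{i-n}\alpha G_i .
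\]
Furthermore $\|g_t-\Pi u_i\|_p\lesssim\eps\sum_{j=i}^nG_j$. The function $\phi_t$ is homogeneous of degree $p-1\geq1$ in $g$, and by \eqref{eq:eta},
\[
|\phi_t(g,w)-\phi_t(g',w)|\lesssim_p(|g|+|g'|)^{p-2}|g-g'||w|_\circ .
\]
In $\EE\phi_t(g_t,w^{(i)})$ we replace $g_t$ by $\Pi u_i$ and then condition on $u_i$. This gives
\[
|\EE\phi_t(g_t,w_t)|\lesssim_p\sum_{i\le n}4^{i-n}\big((n-i+1)\eps^2+\alpha\big)G_n^p\lesssim_p\alpha G_n^p.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:critical}
The function $(\zeta_p-d)/p$ attains its maximum $h_*$ on $[2,\bar p]$. Its smallest maximizer $p_*$ lies in $(d+1,\bar p)$, and the function is strictly increasing on $[2,p_*]$. Moreover $\zeta'_{p_*}=h_*$, and as $\alpha\to0$,
\begin{equation}\label{eq:critical}
p_*\sim\sqrt{\frac{d(d+2)}\alpha},\qquad h_*=1-2\sqrt{\frac{d\alpha}{d+2}}+O(\alpha^{3/4}).
\end{equation}
Finally, $d<\zeta_p<p$ for $p\in[d+1,p_*]$.
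\end{lemma}

\begin{proof}
By \eqref{eq:expansion},
\[
\frac{\zeta_p-d}p=1-\frac dp-\frac{(p+d)\alpha}{d+2}\big(1+O(\sqrt{p\alpha})\big),
\]
and the last bracket lies in $[\frac12,\frac32]$ if $c$ is small. Comparison with $p=\alpha^{-1/2}$ shows that the supremum can be restricted to $p\simeq\alpha^{-1/2}$, where it is attained. In that range the function equals $1-\frac dp-\frac{p\alpha}{d+2}+O(\alpha^{3/4})$, which gives \eqref{eq:critical}. The derivative of the function is $p^{-2}(d+p\zeta_p'-\zeta_p)$, and the bracket here is continuous and nonincreasing by Proposition \ref{prop:C1}. So it is positive before $p_*$ and zero at $p_*$. The last claim follows from the displayed formula.
\end{proof}

\section{The cascade along coarse-grained trajectories}\label{sec:cascade}

We return to \eqref{eq:kraichnan}, with $m=1$. Fix $T>0$ and a nonzero $\rho_0\in L^1\cap L^2$.

\subsection{Zooming in}
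Choose $\ell_0\in(0,1]$ with $\tilde\tau\ell_0^{2-2\alpha}\le T$, and set
\[
\ell_n=\ell_0\lambda^{-n},\qquad t_n=T-\tilde\tau\ell_n^{2-2\alpha},\qquad\EE_n=\EE[\,\cdot\mid\cF_{t_n}].
\]
The definition of $\tilde\tau$ ensures that $t_{n+1}-t_n=\tau\ell_n^{2-2\alpha}$. Consider the flow of the modes $|k|\le1/\ell_n$ of $W$, started at time $t_n$. Let $\Phi_n$ be its value at time $t_{n+1}$ and $\widetilde\Phi_n$ its value at time $T$. The maps
\[
X_n=\Phi_{n-1}\circ\dots\circ\Phi_0,\qquad\widetilde X_n=\widetilde\Phi_n\circ X_n
\]
preserve volume. For $x\in\R^d$ define
\[
u_n^x(y)=\ell_n^{-1}\rho_{t_n}(X_n(x)+\ell_ny),\qquad\tilde g_n(x)=(\nabla\rho_T*\gamma_{\ell_{n+1}^2})(\widetilde X_n(x)).
\]
By \eqref{eq:scaling}, Section \ref{ss:frame} and the uniqueness in Proposition \ref{prop:local},
\begin{equation}\label{eq:cocycle}
u^x_{n+1}=\cT_n^xu_n^x,\qquad\tilde g_n(x)=\Pi\widetilde\cT_n^xu_n^x .
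\end{equation}
Here, for each $x$, the operators $\cT^x_n$ and $\widetilde\cT^x_n$ have mass $\ell_n$ and are independent of $\cF_{t_n}$. Lemma \ref{lem:cone} and \eqref{eq:adm} hold, with the same proofs, when the norms are taken in $L^p_{\omega,x}=L^p(\Omega\times\R^d)$.

\begin{proposition}\label{prop:mean}
For $2\le p\le\bar p$ we have $\|u_n\|_{L^p_{\omega,x}}\lesssim\Lambda_p^n$ for all $n$, and $\|\tilde g_n\|_{L^p_{\omega,x}}\simeq\Lambda_p^n$ for large $n$.
\end{proposition}

\begin{proof}
The function $x\mapsto\|u_0^x\|^2$ is dominated by the convolution of $\rho_{t_0}^2$ with a bounded integrable kernel. So $u_0\in L^p_{\omega,x}$ by Theorem \ref{thm:known}, and the first claim follows from Proposition \ref{prop:exponent}.

By \eqref{eq:ito}, $\EE\rho_t=\rho_0*\gamma_{c_1t}$. Volume preservation and Jensen's inequality give
\[
G(u_n)=\|\nabla\rho_{t_n}*\gamma_{\ell_n^2}\|_{L^p_{\omega,x}}\ge\|\nabla\rho_0*\gamma_{c_1T+1}\|_{L^p}>0 .
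\]
If no $u_n$ were flat, Lemma \ref{lem:cone} ii) would give $G(u_n)\le2H(u_n)\to0$. So some $u_i$ is flat. Then \eqref{eq:cocycle}, \eqref{eq:adm}, Lemma \ref{lem:cone} iii) and Proposition \ref{prop:exponent} give $\|\tilde g_n\|_{L^p_{\omega,x}}\simeq\Lambda_p^{n-i}G(u_i)$ for $n\ge i$.
\end{proof}

\subsection{Decay of correlations}

\begin{lemma}\label{lem:decorrelation}
Let $2\le p\le\bar p$. Let $Y(x)$ be either $|\tilde g_n(x)|^p$, or $N(u^x_{n+1})^p$ with $N$ admissible and $N(e_1)\le1$. For all $q>1$ close enough to $1$ (independently of $n$ and $N$) and every $\cF_{t_n}$-measurable random set $D\subset\R^d$,
\[
\EE_n\Big|\int_D\big(Y(x)-\EE_nY(x)\big)\dd x\Big|^q\lesssim\ell_n^{d(q-1)}\int_D\|u_n^x\|^{pq}\dd x .
\]
\end{lemma}

\begin{proof}
We work conditionally on $\cF_{t_n}$. We claim that, for some $\theta>0$,
\begin{equation}\label{eq:covariance}
|\mathrm{Cov}(Y(x),Y(x'))|\lesssim\|u_n^x\|^p\|u_n^{x'}\|^p\,\brak{(X_n(x)-X_n(x'))/\ell_n}^{-\theta}.
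\end{equation}
Assume this. We change variables by $X_n$ and apply Young's inequality, with the kernel in $L^{q/(2q-2)}$, which is allowed for $q$ close to $1$. The variance of $\int_DY$ is then at most $C\ell_n^{2d(q-1)/q}(\int_D\|u_n^x\|^{pq}\dd x)^{2/q}$. Jensen's inequality gives the lemma.

To prove \eqref{eq:covariance}, rescale so that $\ell_n=1$ and $t_n=0$; the mass is then some $m\le1$. Normalize $\|u_n^x\|=\|u_n^{x'}\|=1$. Let $X,X'$ be the two frames, and assume $|X_0-X_0'|=4R\ge4$, since otherwise there is nothing to prove. The variables $Y=Y(x)$ and $Y'=Y(x')$ are functions of the shifted noises $B^X$ and $B^{X'}$. They are bounded in $L^4$, since $4p\le c_0/\alpha$.

\emph{Step 1: localization.} Let $B_1,B_2$ be new independent cylindrical processes, and put
\[
\hat B=\one_{|z|<R}B^X+\one_{|z|\ge R}B_1,\qquad\hat B'=\one_{|z|<R}B^{X'}+\one_{|z|\ge R}B_2 .
\]
Let $\hat Y,\hat Y'$ be the same functions of these noises. For the local equations driven by $B^X$ and $\hat B$, the left-hand side of \eqref{eq:close} equals
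\begin{equation}\label{eq:tail}
2\int_{|z|\ge R}|K(y-z)-K^<(-z)|^2\dd z\lesssim R^{-1/2}\big\|(e^{ik\cdot y}-\one_{|k|\le1})\sqrt{\mu_m}\,P_k^\perp\big\|_{H^{1/4}(\dd k)}^2 .
\end{equation}
The indicator of the unit ball is a multiplier on $H^{1/4}$, so the jump at $|k|=1$ is harmless. Interpolating between $L^2$ and $H^1$, the dyadic piece $|k|\simeq2^j$ has $H^{1/4}$ norm $O(\brak y2^{j(3/4-\alpha)})$ for $j\le0$ and $O(\brak y2^{-j\alpha})$ for $j\ge0$. So \eqref{eq:tail} is $O(R^{-1/2}\brak y^2)$, uniformly in $m$. Lemma \ref{lem:stability}, with exponent $2p$, gives $\|Y-\hat Y\|_2+\|Y'-\hat Y'\|_2\lesssim R^{-\theta}$ for some $\theta>0$.

\emph{Step 2: independence.} The difference $X-X'$ is a martingale whose quadratic variation grows at rate $O(|X-X'|)$, by \eqref{eq:mu}. Let $\vartheta$ be the first time it has moved by $2R$. Then $\PP(\vartheta\le2)\lesssim1/R$. Before $\vartheta$, the balls of radius $R$ around $X$ and $X'$ are disjoint, so $\hat B$ and $\hat B'$ have no cross-variation. After $\vartheta$, replace their increments by those of $B_1$ and $B_2$. By L\'evy's theorem this produces two independent cylindrical Wiener processes. The corresponding variables $\check Y,\check Y'$ are independent, and they agree with $\hat Y,\hat Y'$ on $\{\vartheta>2\}$. Hence $\|\hat Y-\check Y\|_2+\|\hat Y'-\check Y'\|_2\lesssim R^{-1/4}$, and \eqref{eq:covariance} follows.
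\end{proof}

\subsection{The limiting measure}
A \emph{cell of generation $i$} is the preimage under $X_i$ of a cube of the standard grid of side $c_2\ell_i$, where $c_2=c_2(d)$ is small. Let $\cC_i$ be the family of these cells. If $x,x'$ lie in the same cell, then $u_i^{x'}$ is a translate of $u_i^x$ by a vector of length $O(c_2)$. Translations fix linear functions in $\cV$, and $\chi(\cdot+z)/\chi=1+O(|z|)$ in $C^1_b$ for $|z|\le1$. So we can fix $c_2$ such that
\begin{equation}\label{eq:cell}
|\Pi u_i^{x'}-\Pi u_i^x|\le\tfrac1{10}\|\Pi^\perp u_i^x\|,\qquad\|\Pi^\perp u_i^{x'}\|\le\tfrac{11}{10}\|\Pi^\perp u_i^x\| .
\end{equation}
In particular the values of $\|u_i^x\|$ on a cell are comparable.

Fix $p\in[2,p_*)$ and put
\[
\tilde\pi_n(\dd x)=\Lambda_p^{-pn}|\tilde g_n(x)|^p\dd x,\qquad\beta(q)=d(q-1)+\zeta_{pq}-q\zeta_p .
\]
By Lemma \ref{lem:critical}, $\beta(q)>0$ for $1<q\le p_*/p$.

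\begin{proposition}\label{prop:measure}
There is a finite random measure $\pi$ on $\R^d$ with the following properties.
\begin{itemize}
\item[i)] For $q>1$ close to $1$, $\ \EE\sum_{D\in\cC_i}\pi(D)^q\lesssim\ell_i^{\beta(q)}$.
\item[ii)] There are $C,c'>0$ such that, for all $i\le n$,
\[
\EE\sum_{D\in\cC_i}\Big[\big(\pi(D)-C\tilde\pi_n(D)\big)_++\big(\tilde\pi_n(D)-C\pi(D)\big)_+\Big]\lesssim e^{-c'(n-i)} .
\]
\item[iii)] Almost surely on $\{\rho_T\ne0\}$, $\pi\ne0$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: a martingale.} For $j\le n$ let
\[
\widetilde N_{j,n}(u)=\Lambda_p^{-n}\|\Pi\widetilde\cT_n\cT_{n-1}\cdots\cT_ju\|_p,
\]
where the operators are independent and the one with index $l$ has mass $\ell_l$. These seminorms are admissible, $\widetilde N_{j,n}(e_1)\simeq\Lambda_p^{-j}$, and $\EE_j\tilde\pi_n=\widetilde N_{j,n}(u_j^x)^p\dd x$. For fixed $j$ they are uniformly Lipschitz on the separable space $\cV$. So along a subsequence $n\to\infty$ they converge pointwise, for every $j$, to admissible seminorms $N_j$ with $N_j(e_1)\simeq\Lambda_p^{-j}$. By dominated convergence, $N_j(u)=\|N_{j+1}(\cT_ju)\|_p$. Therefore
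\[
\pi_j(\dd x)=N_j(u_j^x)^p\dd x
\]
is a martingale of positive measures. Let $\pi$ be its almost sure vague limit.

\emph{Step 2: increments.} Put $M_j(D)=\Lambda_p^{-pj}\int_D\|u_j^x\|^p\dd x$. By Proposition \ref{prop:mean}, $\EE M_j(\R^d)\lesssim1$. Let $D\in\cC_i$ and $l\ge i$. Let $\Delta_l$ be the $l$-th increment of one of the martingales $\pi_l(D)$ and $\EE_l\tilde\pi_n(D)$. For the second one $l\le n$, and the last increment is $\Delta_n=\tilde\pi_n(D)-\EE_n\tilde\pi_n(D)$. Lemma \ref{lem:decorrelation}, Proposition \ref{prop:exponent} with exponent $pq$, and \eqref{eq:cell} give
\begin{equation}\label{eq:increment}
\EE_i|\Delta_l|^q\lesssim\Lambda_p^{-pql}\,\ell_l^{d(q-1)}\,\Lambda_{pq}^{pq(l-i)}\int_D\|u_i^x\|^{pq}\dd x\simeq\lambda^{-\beta(q)(l-i)}M_i(D)^q .
\end{equation}
Taking $q$-th roots and summing over $D\in\cC_0$ shows that $\pi_l(\R^d)$ converges in $L^1$. Hence $\EE_l\pi=\pi_l$ as measures, and $\pi_l(D)\to\pi(D)$ for every cell. Summing the increments,
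\begin{equation}\label{eq:Lq}
\EE_i\pi(D)^q\lesssim M_i(D)^q\qquad(D\in\cC_i).
\end{equation}
Now i) follows from \eqref{eq:cell} and Proposition \ref{prop:mean} with exponent $pq$. In the same way, for $i\le j\le n$,
\begin{equation}\label{eq:L1}
\EE\sum_{D\in\cC_i}\big(|\pi(D)-\pi_j(D)|+|\tilde\pi_n(D)-\EE_j\tilde\pi_n(D)|\big)\lesssim\lambda^{-\beta(q)(j-i)/q}.
\end{equation}

\emph{Step 3: proof of ii).} Fix $u\in\cV$ and put $u'=\cT_{n-1}\cdots\cT_ju$. Then $N_j(u)=\|N_n(u')\|_p$ and $\widetilde N_{j,n}(u)=\|\widetilde N_{n,n}(u')\|_p$. If $u'$ is flat, these numbers are comparable by \eqref{eq:adm}. Otherwise no intermediate iterate is flat, and both are $O(\Lambda_p^{-n}2^{j-n}\|u\|)$ by Lemma \ref{lem:cone} ii). Consequently
\[
\pi_j(D)\le C\,\EE_j\tilde\pi_n(D)+C(2\Lambda_p)^{p(j-n)}M_j(D),
\]
and the same holds with $\pi_j$ and $\EE_j\tilde\pi_n$ exchanged. Since $2\Lambda_p>1$, this and \eqref{eq:L1} with $j=\lfloor(i+n)/2\rfloor$ prove ii).

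\emph{Step 4: proof of iii).} Call generation $i$ \emph{good} if $\|\Pi^\perp u_i^x\|<\frac12|\Pi u_i^x|$ for some $x$. For the cell $D$ of such a point, \eqref{eq:cell} and \eqref{eq:adm} give $\EE_i\pi(D)=\pi_i(D)\simeq M_i(D)>0$. By \eqref{eq:Lq} and H\"older's inequality, $\PP(\pi\ne0\mid\cF_{t_i})$ is bounded below by a positive constant whenever generation $i$ is good. By L\'evy's zero-one law, $\pi\ne0$ almost surely on the event that infinitely many generations are good.

Fix $i$, and let $\mathcal A_n\in\cF_{t_n}$ be the event that none of the generations $i,\dots,n$ is good. The field $\one_{\mathcal A_n}u_n$ satisfies $G\le2H$. So Lemma \ref{lem:cone} ii) gives $\|\one_{\mathcal A_n}u_n\|_{L^p_{\omega,x}}\to0$. Thus $\nabla\rho_{t_n}*\gamma_{\ell_n^2}\to0$ in $L^p(\mathcal A\times\R^d)$, where $\mathcal A=\bigcap_n\mathcal A_n$. Since $\rho$ is weakly continuous in $L^2$, we get $\nabla\rho_T=0$, and so $\rho_T=0$, almost surely on $\mathcal A$.
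\end{proof}

\subsection{Geometry of the cells}
The measure $\pi$ lives on the starting points of the trajectories. The next lemma carries it to time $T$.

\begin{lemma}\label{lem:geometry}
Almost surely $\widetilde X_n$ converges locally uniformly to a map $X_\infty$. Moreover, for every $\eta>0$, every bounded set $F$ and all large $i$:
\begin{itemize}
\item[i)] if $D\in\cC_i$ meets $F$, then $X_\infty(D)\cup\bigcup_{n\ge i}\widetilde X_n(D)$ has diameter at most $\ell_i^{1-\eta}$;
\item[ii)] the points of $F$ that $X_\infty$ sends into any given ball of radius $\ell_i$ lie in at most $\ell_i^{-\eta}$ cells of $\cC_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Xi_n$ be any of the random fields
\[
\nabla\widetilde\Phi_n,\quad\nabla\widetilde\Phi_n^{-1},\quad\ell_n^{\alpha-1}(\Phi_n-\mathrm{id}),\quad\ell_n^{\alpha-1}(\widetilde\Phi_n-\mathrm{id}),\quad\ell_n^{-1}(\widetilde\Phi_{n+1}\circ\Phi_n-\widetilde\Phi_n).
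\]
We claim that all moments of $\Xi_n(z)$ and $\ell_n\nabla\Xi_n(z)$ are bounded uniformly in $n$ and $z$. After the rescaling \eqref{eq:scaling}, the flows run for a time at most $2$, and every derivative of $W^<$ of positive order has variance bounded uniformly in $m$. This gives the standard moment bounds for derivatives of the flows \cite[Section 4.6]{Kun}. The inverse $\widetilde\Phi_n^{-1}$ has the same law as $\widetilde\Phi_n$, by time reversal. The third and fourth fields are Gaussian at each point, with bounded variance. The last one is the rescaled difference of two trajectories that start together and are driven by the modes $|k|\le\lambda$ and $|k|\le1$. This difference is a martingale whose quadratic variation grows at rate $O(1+|\cdot|)$. The claim follows.

Let $\delta>0$ be small. By the Sobolev inequality on cubes of side $\ell_n$ and the Borel--Cantelli lemma, almost surely $|\Xi_n(z)|\le\ell_n^{-\delta}\brak z$ for all $z$ and all large $n$. The bounds on the third and fourth fields show that all trajectories under consideration stay in a bounded set. There, $|\widetilde X_{n+1}-\widetilde X_n|\lesssim\ell_n^{1-\delta}$, and the maps $\widetilde\Phi_i^{\pm1}$ have Lipschitz constants $O(\ell_i^{-\delta})$; these constants are random. This gives the convergence, and a diameter $O(\ell_i^{1-\delta})$ in i). In ii), $X_i$ maps the points in question into a ball of radius $O(\ell_i^{1-2\delta})$. It remains to take $2d\delta<\eta$.
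\end{proof}

\section{Rigorous statements and proofs of the main results}\label{sec:main}

Recall the structure functions \eqref{eq:Sp}, where $\rho$ is the inviscid solution of Theorem \ref{thm:known} with $m=1$.

\begin{theorem}\label{thm:mean}
For every $d\ge2$ there are $\alpha_0,c>0$ such that the following holds for $0<\alpha\le\alpha_0$. There is a concave function $p\mapsto\zeta_p$ on $[2,c/\alpha]$, depending only on $d$ and $\alpha$, such that
\[
0<\liminf_{r\to0}\frac{\EE S_p(r)}{r^{\zeta_p}}\le\limsup_{r\to0}\frac{\EE S_p(r)}{r^{\zeta_p}}<\infty
\]
for every nonzero $\rho_0\in L^1\cap L^2$, every $T>0$ and every $p\in[2,c/\alpha]$. The function is $C^1$ in the interior of the interval, and
\[
\Big|\zeta_p-p(1-\alpha)+\frac{p(p-2)}{d+2}\,\alpha\Big|\le\min\big\{C_d\,p^{5/2}\alpha^{3/2},\,C_{d,p}\,\alpha^2\big\}.
\]
\end{theorem}

\begin{proof}
The properties of $\zeta_p$ are Propositions \ref{prop:C1} and \ref{prop:expansion}. It remains to pass from mollified gradients to increments.

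Let $\|\cdot\|$ be the norm of $L^p(\R^d)$ or of $L^p_{\omega,x}$. Put $\delta_zf=f(\cdot+z)-f$, and
\[
\mathsf G(r)=\|\nabla f*\gamma_{r^2}\|,\qquad\mathsf S(r)=\Big(\int_{S^{d-1}}\|\delta_{re}f\|^p\dd e\Big)^{1/p}.
\]
The function $\mathsf G$ is nonincreasing. We claim that
\begin{equation}\label{eq:besov}
r\,\mathsf G(r)\lesssim\mathsf S(r)\le\sup_{|z|\le r}\|\delta_zf\|\lesssim\int_0^r\mathsf G(s)\dd s .
\end{equation}
For the last inequality, use $\|\delta_zf\|\le2\|f*\gamma_{r^2}-f\|+r\mathsf G(r)$, together with
\[
f*\gamma_{r^2}-f=\int_0^rs\,\Delta f*\gamma_{s^2}\dd s,\qquad s\|\Delta f*\gamma_{s^2}\|\lesssim\mathsf G(s/2).
\]
For the first, note that since $d\geq2$, a vector of length $r'$ is a sum of at most $2+r'/r$ vectors of length $r$. Averaging over rotations gives $\mathsf S(r')\le(2+r'/r)\mathsf S(r)$. Hence $\mathsf G(r)\le\int\mathsf S(|y|)|\nabla\gamma_{r^2}(y)|\dd y\lesssim\mathsf S(r)/r$. The same proof works for $p=\infty$.

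Take $f=\rho_T$ and the norm of $L^p_{\omega,x}$. Since $\widetilde X_n$ preserves volume, Proposition \ref{prop:mean} and \eqref{eq:zeta} give $\mathsf G(\ell_{n+1})\simeq\ell_n^{\zeta_p/p-1}$ for large $n$. By monotonicity, $\mathsf G(r)\simeq r^{\zeta_p/p-1}$ for small $r$. As $\zeta_p>0$, \eqref{eq:besov} concludes the proof.
\end{proof}

When $\rho_T$ is continuous, we define its H\"older exponent at $x$ by
\[
h(x)=\liminf_{r\to0}\frac{\log\osc_{|y-x|\le r}\rho_T(y)}{\log r}.
\]
For values below $1$ this is the usual pointwise exponent.

\begin{theorem}\label{thm:as}
Let $d,\alpha,\rho_0,T$ be as in Theorem \ref{thm:mean}. Let $h_*$ be the maximum of $(\zeta_p-d)/p$ and $p_*$ its smallest maximizer; they satisfy \eqref{eq:critical}. Each of the following statements holds almost surely on $\{\rho_T\ne0\}$, with an exceptional set that may depend on $p$.
\begin{itemize}
\item[a)] If $2\le p<p_*$, then
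\[
0<\liminf_{r\to0}\frac{S_p(r)}{r^{\zeta_p}}\le\limsup_{r\to0}\frac{S_p(r)}{r^{\zeta_p}}<\infty .
\]
\item[b)] If $p_*\le p<\infty$, then $\log S_p(r)/\log r\to d+ph_*$ as $r\to0$. Moreover $\rho_T\in C^h(\R^d)$ for every $h<h_*$, and for no $h>h_*$.
\item[c)] If $d+1\le p<p_*$ and $h=\zeta_p'$, then
\[
\dim_H\{x\in\R^d:h(x)=h\}=d+ph-\zeta_p=\min_{2\le p'\le c/\alpha}(d+p'h-\zeta_{p'}).
\]
\end{itemize}
The values of $h$ in c) cover the interval $(h_*,\zeta'_{d+1}]$, and $\zeta'_{d+1}=1-O(\alpha)$.
\end{theorem}

\begin{proof}
The last sentence follows from the continuity of $\zeta'$, concavity and \eqref{eq:expansion}. Put $\mathsf G_p(r)=\|\nabla\rho_T*\gamma_{r^2}\|_{L^p(\R^d)}$. In the pathwise estimates below, constants may be random.

\emph{Proof of a).} Proposition \ref{prop:measure} ii) with $i=0$ and the Borel--Cantelli lemma give
\[
C^{-1}\pi(\R^d)\le\liminf_n\tilde\pi_n(\R^d)\le\limsup_n\tilde\pi_n(\R^d)\le C\pi(\R^d).
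\]
We have $\tilde\pi_n(\R^d)=\Lambda_p^{-pn}\mathsf G_p(\ell_{n+1})^p$, and $\pi\ne0$ on $\{\rho_T\ne0\}$. So $\mathsf G_p(r)\simeq r^{\zeta_p/p-1}$ for small $r$, and \eqref{eq:besov} applies.

\emph{Proof of b).} Let $2<p_1<p_2<p_*$ be rational and let $p\in[p_*,\infty]$. Young's inequality and the proof of a) give
\[
\mathsf G_p(2r)\lesssim r^{d/p-d/p_1}\mathsf G_{p_1}(r)\lesssim r^{d/p-1+(\zeta_{p_1}-d)/p_1}.
\]
In the other direction, using also concavity,
\[
r^{-d/p}\mathsf G_p(r/2)\gtrsim\mathsf G_\infty(r)\ge\Big(\frac{\mathsf G_{p_2}(r)^{p_2}}{\mathsf G_{p_1}(r)^{p_1}}\Big)^{1/(p_2-p_1)}\gtrsim r^{\zeta'_{p_1}-1}.
\]
As $p_1\to p_*$, both $(\zeta_{p_1}-d)/p_1$ and $\zeta'_{p_1}$ tend to $h_*$, by Proposition \ref{prop:C1} and Lemma \ref{lem:critical}. Hence $\mathsf G_p(r)=r^{d/p+h_*-1+o(1)}$, and \eqref{eq:besov} gives b). In particular $\rho_T$ is bounded and continuous.

\emph{Proof of c).} Put $\mathfrak d=d+ph-\zeta_p>0$. It equals the stated minimum by concavity.

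\emph{Step 1: the upper bound.} This is the classical covering argument \cite{Jaf}. Recall that $d<\zeta_p<p$. By a), $\rho_T\in W^{s,p}$ for $d/p<s<\zeta_p/p$. Morrey's inequality then gives $\sum_Q(\osc_{3Q}\rho_T)^p\lesssim r^{sp-d}$, where $Q$ runs over the dyadic cubes of side $r$. So at most $Cr^{sp-d-ph''}$ of these cubes satisfy $\osc_{3Q}\rho_T\ge r^{h''}$. A point with $h(x)<h''$ lies in such cubes for arbitrarily small $r$. It follows that, for every $h'$,
\begin{equation}\label{eq:upper}
\dim_H\{x:h(x)\le h'\}\le\max\{0,\,d+ph'-\zeta_p\}.
\end{equation}

\emph{Step 2: a measure of dimension $\mathfrak d$.} Let $\bar\pi$ be the image of $\pi$ under $X_\infty$. Fix $0<s<\mathfrak d$. Since $\beta(q)/(q-1)\to\mathfrak d$ as $q\downarrow1$, we can choose $q$ with $\beta(q)>s(q-1)$. By Proposition \ref{prop:measure} i), the cells $D\in\cC_i$ with $\pi(D)>\ell_i^s$ have total expected mass $O(\ell_i^{\beta(q)-s(q-1)})$, which is summable. So $\pi$ is almost surely carried by the union of the sets
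\[
F_j=\{x:\ |x|\le j,\ \text{and }\pi(D)\le\ell_i^s\text{ whenever }x\in D\in\cC_i,\ i\ge j\}.
\]
By Lemma \ref{lem:geometry} ii), the image of $\pi|_{F_j}$ gives mass at most $\ell_i^{s-\eta}$ to every ball of radius $\ell_i$, for large $i$. Since $s$ and $\eta$ are arbitrary, $\bar\pi$ vanishes on all sets of Hausdorff dimension less than $\mathfrak d$.

\emph{Step 3: the exponent at $\bar\pi$-typical points.} Fix a small $\eta>0$. For small $\delta>0$, Proposition \ref{prop:mean} gives
\[
\EE\,\tilde\pi_n\big\{|\tilde g_n|\le\ell_n^{h-1+\eta}\big\}\le\Lambda_p^{-pn}\ell_n^{\delta(h-1+\eta)}\,\EE\int|\tilde g_n|^{p-\delta}\dd x\lesssim\ell_n^{\zeta_{p-\delta}-\zeta_p+\delta(h+\eta)}.
\]
The last exponent is $\delta\eta+o(\delta)$, hence positive. Let $i=\lfloor(1-\eta)n\rfloor$. By Proposition \ref{prop:measure} ii), the cells of $\cC_i$ on which $|\tilde g_n|\le\ell_n^{h-1+\eta}$ everywhere have total expected $\pi$-mass exponentially small in $n$. We apply the Borel--Cantelli lemma and Lemma \ref{lem:geometry} i). Almost surely, for $\bar\pi$-almost every $z$ and all large $n$, there is $z_n$ with
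\[
|z_n-z|\le\ell_n^{1-2\eta},\qquad|\nabla\rho_T*\gamma_{\ell_{n+1}^2}(z_n)|>\ell_n^{h-1+\eta}.
\]
Since $\rho_T$ is bounded, the part of this convolution at distance more than $\ell_n^{1-2\eta}$ from $z_n$ is smaller than any power of $\ell_n$. So the oscillation of $\rho_T$ on the ball of radius $2\ell_n^{1-2\eta}$ around $z$ is at least a constant times $\ell_n^{h+\eta}$. Letting $\eta\to0$ along a sequence gives $h(z)\le h$ for $\bar\pi$-almost every $z$.

\emph{Step 4: conclusion.} By \eqref{eq:upper}, the set $\{x:h(x)<h\}$ is a countable union of sets of dimension less than $\mathfrak d$. By Step 2 it is $\bar\pi$-null. So $\bar\pi$ is carried by $\{x:h(x)=h\}$. On $\{\rho_T\ne0\}$ the measure $\bar\pi$ is nonzero, and Step 2 shows that this set has dimension at least $\mathfrak d$. The reverse inequality is \eqref{eq:upper}.
\end{proof}

\end{document}
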